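\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\II}{\mathrm{II}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title[Faber-Krahn inequalities with constants of optimal order]{Sharp quantitative Faber-Krahn inequalities\\ with constants of optimal order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brasco, De Philippis and Velichkov proved that the Faber-Krahn deficit controls the square of the Fraenkel asymmetry, with an unspecified constant depending on the dimension $N$. We show that the constant $1/2500$ works in every dimension. More generally, we determine up to an absolute factor the best stability constant for the embeddings $W^{1,p}_0(\Omega)\hookrightarrow L^q(\Omega)$, for all $1<p\le N$ and all subcritical $q$. Along the way we prove the quantitative isoperimetric inequality with a constant of the optimal order $1/N$.
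\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $N\ge 2$ and let $\Omega\subset\R^N$ be a nonempty open set of finite measure. Consider exponents
\begin{equation}\label{range}
1<p\le N,\qquad 1\le q<p^*,
\end{equation}
where $p^*=Np/(N-p)$ if $p<N$ and $p^*=+\infty$ if $p=N$, and set
\[
\lambda_{p,q}(\Omega)=\min\left\{\int_\Omega|\nabla u|^p\,dx\,:\,u\in W^{1,p}_0(\Omega),\ \|u\|_{L^q(\Omega)}=1\right\}.
\]
The case of main interest is $p=2$. Indeed $\lambda(\Omega):=\lambda_{2,2}(\Omega)$ is the first Dirichlet eigenvalue of the Laplacian, and $1/\lambda_{2,1}(\Omega)$ is the torsional rigidity. With
\[
\gamma=\frac pN+\frac pq-1>0,
\]
the product $|\Omega|^\gamma\lambda_{p,q}(\Omega)$ is invariant under dilations, and the \emph{Faber-Krahn inequality} says that it is smallest when $\Omega$ is a ball $B$.

The stability of this inequality is usually measured by the \emph{Fraenkel asymmetry}
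\[
\A(\Omega)=\min\left\{\frac{|\Omega\Delta B|}{|\Omega|}\,:\,B\text{ is a ball with }|B|=|\Omega|\right\}\in[0,2).
\]
The first stability results are due to Melas \cite{Me} and to Hansen and Nadirashvili \cite{HN}. Estimates for arbitrary sets in all dimensions, with a non-optimal power of $\A$, can be found in \cite{FMP2} and \cite[Theorem 2.10]{BD}. The optimal power was reached by Brasco, De Philippis and Velichkov \cite{BDV}. Settling a conjecture of Bhattacharya and Weitsman and of Nadirashvili, they proved for $p=2$ that
\begin{equation}\label{bdv}
|\Omega|^\gamma\lambda_{p,q}(\Omega)-|B|^\gamma\lambda_{p,q}(B)\ge\sigma\,\A(\Omega)^2
\end{equation}
for some $\sigma=\sigma(N,q)>0$. Fusco and Zhang \cite{FZ} extended the result to the $p$-Laplacian. Allen, Kriventsov and Neumayer \cite{AKN1,AKN2} showed that the deficit also controls the distance between eigenfunctions. These proofs use compactness and give no information on the size of $\sigma$.

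Finding an explicit constant was posed as \cite[Open Problem 2]{BD}. Guerra, Machado and Ramos \cite{GMR} recently gave a direct proof of \eqref{bdv} for the eigenvalue and the torsional rigidity, with a constant which is computable for each $N$. Their method has been carried over to the fractional Laplacian in \cite{GNR}. The theorems of \cite{GMR} make no claim on the value of the constant or on its behaviour for large $N$.

The same question arises for the \emph{isoperimetric deficit}
\[
\delta(E)=\frac{P(E)}{N\omega_N^{1/N}|E|^{(N-1)/N}}-1,
\]
where $P$ is the perimeter and $\omega_N$ is the measure of the unit ball. The inequality $\delta(E)\ge c_N\,\A(E)^2$ is due to Fusco, Maggi and Pratelli \cite{FMP1}. Figalli, Maggi and Pratelli \cite{FiMP} obtained an explicit $c_N$, which decays like a high power of $1/N$. As far as we know, the true order of $c_N$ had not been determined. Optimal dependence on the dimension is known for the Gaussian isoperimetric inequality \cite{BBJ} and for the Sobolev and logarithmic Sobolev inequalities \cite{DEFFL}.

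\subsection{The results of this paper}
We find the size of the best constant in \eqref{bdv} as a function of all the parameters. Define the relative deficit $D$ and the number $\tau$ by
\[
D(\Omega)=\frac{|\Omega|^\gamma\lambda_{p,q}(\Omega)}{|B|^\gamma\lambda_{p,q}(B)}-1,
\qquad
\tau=\min\left\{\frac pN,\ \gamma\right\}=
\begin{cases}
p/N,&\text{if } q\le p,\\
p/q-p/p^*,&\text{if } q\ge p.
\end{cases}
\]

\begin{main}
Let $N\ge2$ and let $p,q$ satisfy \eqref{range}. Every nonempty open set $\Omega\subset\R^N$ of finite measure satisfies
\begin{equation}\label{maineq}
D(\Omega)\ge\frac{\tau}{20000}\,\A(\Omega)^2 .
\end{equation}
Conversely, for all such $N,p,q$ there is an open set with $\A(\Omega)>0$ and $D(\Omega)\le3\,\tau\,\A(\Omega)^2$.
\end{main}

For $p=2$ and $1\le q\le2$, which includes the Saint-Venant inequality, \eqref{maineq} reads $D(\Omega)\ge10^{-4}\A(\Omega)^2/N$. For the eigenvalue it follows that the constant in \eqref{bdv} does not depend on the dimension at all.

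\begin{cor}\label{cor:free}
For every $N\ge2$ and every nonempty open set $\Omega\subset\R^N$ of finite measure,
\[
|\Omega|^{2/N}\lambda(\Omega)-|B|^{2/N}\lambda(B)\ge\frac1{2500}\,\A(\Omega)^2 .
\]
In no dimension can $1/2500$ be replaced by $160$.
\end{cor}

The proof relies on the corresponding statement for the perimeter.

\begin{theorem}\label{thm:iso}
For every $N\ge2$ and every set $E\subset\R^N$ of finite perimeter with $0<|E|<\infty$,
\[
\delta(E)\ge\frac{1}{1024\,N}\,\A(E)^2 .
\]
\end{theorem}

The order $1/N$ is optimal, since two distant equal balls have $\A=1$ and $\delta=2^{1/N}-1\le1/N$. The numerical factors in these statements are not optimal, and we do not identify the exact best constants. We do not treat $p>N$, nor the stronger distances of \cite{AKN1,AKN2}.

\subsection{Strategy of the proof}
Both \cite{BDV} and \cite{GMR} pass from the torsional rigidity to the eigenvalue through the Kohler-Jobin inequality. This multiplies a small relative deficit by $2/(N+2)$, so it cannot lead to Corollary \ref{cor:free}. We work directly with a function $u$ achieving $\lambda_{p,q}(\Omega)$.

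In Section \ref{sec:level} we select a superlevel set of $u$ with small isoperimetric deficit, and we transfer its asymmetry to $\Omega$ with no loss in the exponent. That such a transfer is possible is the key idea of \cite{GMR}, where the asymmetry of the level sets is differentiated and the strong isoperimetric inequality of Fusco and Julin \cite{FJ} is used. Our mechanism is different. If $u^*$ is a Schwarz symmetrization of $u$, the energies of $\max\{u,u^*\}$ and $\min\{u,u^*\}$ add up to those of $u$ and $u^*$. The measures of their level sets differ from those of $u$ by opposite amounts, which record the asymmetry. When the Faber-Krahn inequality is applied to suitable modifications of both functions, the first order terms cancel and a quadratic gain remains.

Sections \ref{sec:stable} and \ref{sec:selection} prove Theorem \ref{thm:iso}. As in the selection principle of Cicalese and Leonardi \cite{CL}, we replace the given set by a minimizer of a penalized functional. The penalization is a bulk term in the spirit of \cite{ATW}. We then use the second variation instead of compactness, an idea taken from the work of Barchiesi, Brancolini and Julin \cite{BBJ} in Gauss space. The second variation gives a Poincar\'e inequality on the boundary, with a constant of order $N$. Tested with the function used by Barbosa and do Carmo \cite{BdC}, it also bounds the distance of the second fundamental form from the identity. Together these two facts force the minimizer to be close to a ball. Regularity theory enters only qualitatively, and no earlier quantitative inequality is used.

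Section \ref{sec:final} combines these steps and gives the examples which show optimality. Throughout the paper we write $n=N-1$, and $B_r$ is the ball of radius $r$ centered at the origin.

\section{First step: from one level set to the whole domain}\label{sec:level}

Let $p,q$ satisfy \eqref{range} and set $\kappa=1-p/N\in[0,1)$, so that $\kappa+\gamma=p/q$. Let $\lambda_0$ be the value of $\lambda_{p,q}$ on a ball of unit measure, and put $\E(v)=\lambda_0^{-1}\int_{\R^N}|\nabla v|^p\,dx$. By scaling,
\begin{equation}\label{fk}
\E(v)\ge V^{-\gamma}\,\|v\|_{L^q}^p\qquad\text{if $v\in W^{1,p}(\R^N)$ vanishes outside a ball of measure $V$.}
\end{equation}

In this section $|\Omega|=1$ and $D=D(\Omega)$. We fix a nonnegative function $u$ achieving $\lambda_{p,q}(\Omega)$, with $\|u\|_{L^q}=1$, and extend it by zero. We denote by $u^*$ its Schwarz symmetrization, about a center to be chosen later, and we set
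\[
\Omega_t=\{u>t\},\qquad\Omega_t^*=\{u^*>t\},\qquad\mu(t)=|\Omega_t|=|\Omega^*_t|.
\]
By the coarea formula,
\[
e(I)=\frac1{\lambda_0}\int_{\{u\in I\}}|\nabla u|^p\,dx,\qquad e^*(I)=\frac1{\lambda_0}\int_{\{u^*\in I\}}|\nabla u^*|^p\,dx
\]
are absolutely continuous measures on $(0,\infty)$. We recall the level-wise form of the P\'olya-Szeg\H{o} principle (see \cite{Ta,BZ}). For a.e. $t\in(0,\sup u)$ their densities satisfy
\begin{equation}\label{ps}
\frac{de}{dt}\ge\frac{P(\Omega_t)^p}{\lambda_0\,|\mu'(t)|^{p-1}},\qquad
\frac{de^*}{dt}=\frac{P(\Omega^*_t)^p}{\lambda_0\,|\mu'(t)|^{p-1}},\qquad\text{hence}\qquad
\frac{de^*}{dt}\le\big(1+\delta(\Omega_t)\big)^{-p}\,\frac{de}{dt}.
\end{equation}
In particular $e^*\le e$, and \eqref{fk} gives
\begin{equation}\label{total}
1+D=e(0,\infty)\ge e^*(0,\infty)\ge\mu(0)^{-\gamma}\ge1+\gamma\,(1-\mu(0))\ge1 .
\end{equation}

\begin{lemma}[Choice of the level]\label{lm:level}
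Let $D<\theta<1$. There is $t_1>0$ such that $\Omega_{t_1}$ has positive measure and finite perimeter, and
\begin{equation}\label{level}
e(0,t_1)\le\theta\,(1+D),\qquad\int_0^{t_1}q\,t^{q-1}\mu(t)\,dt\le\theta,\qquad p\,\delta(\Omega_{t_1})\le\frac{D}{\theta-D}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $T$ with $e(0,T)=\theta(1+D)$. By \eqref{ps} and \eqref{total},
\[
\int_0^T\Big(1-\big(1+\delta(\Omega_t)\big)^{-p}\Big)\,de(t)\le e(0,T)-e^*(0,T)\le D .
\]
Hence the integrand is at most $D/\theta$ at some $t_1\in(0,T)$ for which $\Omega_{t_1}$ has positive measure and finite perimeter. The first and third inequalities follow, since $1+p\delta\le(1+\delta)^p$.

For the second, we differentiate the Rayleigh quotient of $u+s\min\{u,t_1\}$ at $s=0$. This gives
\[
e(0,t_1)=(1+D)\int u^{q-1}\min\{u,t_1\}\,dx\ge(1+D)\int\min\{u,t_1\}^q\,dx,
\]
and the last integral equals $\int_0^{t_1}q\,t^{q-1}\mu(t)\,dt$.
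\end{proof}

\begin{prop}[Transfer of the asymmetry]\label{prop:transfer}
Let $\theta$ and $t_1$ be as in Lemma \ref{lm:level}, and let $a_1=\A(\Omega_{t_1})/2$. There is a number $\bar a\in[a_1,1)$ such that
\begin{equation}\label{transfer}
\A(\Omega)\le2\,\bar a+\frac{2D}{\gamma}\qquad\text{and}\qquad
\gamma\,(1-\theta)^2(\bar a-a_1)^2\le2D+\frac{3p}{2N}\,\theta\,\bar a^2 .
\end{equation}
\end{prop}

\begin{proof}
We center $u^*$ so that $\Omega^*_{t_1}$ is an optimal ball for $\A(\Omega_{t_1})$, and define
\[
a(t)=\frac{|\Omega_t\setminus\Omega_t^*|}{\mu(t)}\quad\text{for }0\le t\le t_1,\qquad\bar a=\sup_{[0,t_1]}a .
\]
Then $a(t_1)=a_1$. Also $\bar a<1$, because $1-a(t)\ge|\Omega_{t_1}\cap\Omega^*_{t_1}|>0$. Comparing $\Omega$ with the ball of unit measure concentric with $\Omega_0^*$, we get $\A(\Omega)/2\le a(0)+1-\mu(0)$. By \eqref{total} this proves the first inequality in \eqref{transfer}.

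For the second we may assume $\bar a>a_1$. Put $\bar b=(1-\theta)a_1+\theta\bar a$, so that $a_1<\bar b<\bar a$. Pick $t_0\in[0,t_1)$ such that $a_0:=a(t_0)>\bar b$. We shall use the function
\[
\psi(x)=(1+x)^\kappa+(1-x)^\kappa,\qquad0\le x<1,
\]
which is concave and nonincreasing, with $\psi(0)=2$.

\smallskip\noindent
$\bullet$ \emph{Two competitors.} Let $u_+=\max\{u,u^*\}$ and $u_-=\min\{u,u^*\}$. For $0\le t\le t_1$,
\[
|\{u_\pm>t\}|=(1\pm a(t))\,\mu(t).
\]
Let $\tilde a$ be equal to $a_0$ on $[0,t_0]$, to $a$ on $[t_0,t_1]$, and to $a_1$ on $[t_1,\infty)$. The functions $(1\pm\tilde a)\mu$ are nonincreasing and right-continuous. They are therefore the distribution functions of two radially nonincreasing functions $v_\pm\ge0$. Each $v_\pm$ vanishes outside a ball of measure $1\pm a_0$, and
\[
\|v_\pm\|_{L^q}^q=1\pm b,\qquad\text{where}\quad b=\int_0^\infty q\,t^{q-1}\,\tilde a(t)\,\mu(t)\,dt .
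\]
Since $\int_0^\infty q\,t^{q-1}\mu\,dt=1$, the second inequality in \eqref{level} gives $0\le b\le\bar b<a_0$.

\smallskip\noindent
$\bullet$ \emph{Upper bound for the energies.} We split a nonnegative function $v$ into the three layers
\[
T_1v=\min\{v,t_0\},\qquad T_2v=\min\{v,t_1\}-\min\{v,t_0\},\qquad T_3v=(v-t_1)_+,
\]
whose energies add up to $\E(v)$. By construction, $T_1v_\pm$ is obtained from $T_1u^*$ by a dilation which multiplies volumes by $1\pm a_0$, and thus the energy by $(1\pm a_0)^\kappa$. The same holds for $T_3v_\pm$ and $T_3u^*$, with $a_1$ in place of $a_0$. Finally, $T_2v_\pm$ is the Schwarz symmetrization of $T_2u_\pm$. So $v_\pm\in W^{1,p}(\R^N)$. Since $T_2$ commutes with $\max$ and $\min$,
\[
\E(T_2v_+)+\E(T_2v_-)\le\E(T_2u_+)+\E(T_2u_-)=e(t_0,t_1)+e^*(t_0,t_1).
\]
Using $e^*\le e$, $\psi\le2$ and the first inequality in \eqref{level}, we obtain
\begin{equation}\label{upper}
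\begin{split}
\E(v_+)+\E(v_-)&\le2\,e(0,t_1)+\psi(a_1)\,e(t_1,\infty)\\
&\le(1+D)\big(2\theta+(1-\theta)\psi(a_1)\big)\le2D+2\theta+(1-\theta)\psi(a_1).
\end{split}
\end{equation}

\smallskip\noindent
$\bullet$ \emph{Lower bound for the energies.} By \eqref{fk}, the identity $p/q=\kappa+\gamma$ and the inequality $x^\gamma\ge1+\gamma\log x$,
\[
\E(v_+)+\E(v_-)\ge\sum_\pm(1\pm b)^\kappa\left(\frac{1\pm b}{1\pm a_0}\right)^\gamma
\ge\psi(b)+\gamma\sum_\pm(1\pm b)^\kappa\log\frac{1\pm b}{1\pm a_0}.
\]
The logarithm is negative for the sign $+$ and positive for the sign $-$. Since $(1+b)^\kappa\le1+b$ and $(1-b)^\kappa\ge1-b$, the last sum is at least
\[
\sum_\pm(1\pm b)\log\frac{1\pm b}{1\pm a_0}\ge(a_0-b)^2 .
\]
To check this inequality, note that the left-hand side, as a function of $b$, vanishes with its derivative at $a_0$ and has second derivative $2/(1-b^2)\ge2$. As $b\le\bar b<a_0$, we conclude that
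\begin{equation}\label{lower}
\E(v_+)+\E(v_-)\ge\psi(\bar b)+\gamma\,(a_0-\bar b)^2 .
\end{equation}

\smallskip\noindent
$\bullet$ \emph{Conclusion.} We compare \eqref{upper} with \eqref{lower} and let $a_0$ tend to $\bar a$. We have $\bar a-\bar b=(1-\theta)(\bar a-a_1)$, and $\psi(\bar b)\ge(1-\theta)\psi(a_1)+\theta\psi(\bar a)$ by concavity. Therefore
\[
\gamma\,(1-\theta)^2(\bar a-a_1)^2\le2D+\theta\,\big(2-\psi(\bar a)\big).
\]
The power series of $2-\psi$ contains only even positive powers, with nonnegative coefficients. Hence
\[
2-\psi(\bar a)\le(2-2^\kappa)\,\bar a^2=2\,(1-2^{-p/N})\,\bar a^2\le\frac{3p}{2N}\,\bar a^2,
\]
and \eqref{transfer} follows.
\end{proof}

\section{Second step: stable sets are close to balls}\label{sec:stable}

Let $E$ be a set whose reduced boundary $\Sigma=\partial^*E$ is a smooth hypersurface. We denote by $\nu$ the outer normal, by $\II=\nabla\nu$ the second fundamental form and by $H$ its trace. Thus $\II=\mathrm{Id}$ and $H=n$ on the unit sphere. In this section and in the Appendix, $\nabla$ and $\Delta$ are the tangential operators on $\Sigma$, while $Dg$ is the gradient in $\R^N$ of a function $g$. Integrals over $\Sigma$ are taken with respect to $\mathcal H^n$, and $\av{\,\cdot\,}$ is the average over $\Sigma$. We call $\X$ the space of bounded smooth functions $f$ on $\Sigma$ with $\nabla f\in L^2(\Sigma)$.

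\begin{definition}\label{def:stable}
Let $g\in C^\infty(\R^N)$. A bounded set $E$ of positive measure and finite perimeter is \emph{$g$-stable} if:
\begin{enumerate}
\item[(a)] $\Sigma$ is a smooth hypersurface, $\II\in L^2(\Sigma)$, and there are compactly supported Lipschitz functions $\zeta_k:\Sigma\to[0,1]$ with $\zeta_k\to1$ pointwise and $\int_\Sigma|\nabla\zeta_k|^2\to0$;
\item[(b)] $H+g$ is constant on $\Sigma$;
\item[(c)] every $f\in\X$ with $\av f=0$ satisfies
\[
\av{|\nabla f|^2-|\II|^2f^2+(Dg\cdot\nu)\,f^2}\ge0 .
\]
\end{enumerate}
\end{definition}

Condition (a) allows us to ignore the singular part of $\partial E$. Indeed, integrating by parts against $\zeta_k\phi$ and letting $k\to\infty$, we get
\begin{equation}\label{ibp}
\av{\nabla\phi\cdot\nabla\xi}=-\av{\phi\,\Delta\xi}\qquad\text{for all }\phi,\xi\in\X\text{ with }\Delta\xi\in L^1(\Sigma).
\end{equation}

\begin{prop}\label{prop:stable}
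Let $E$ be $g$-stable, and scaled so that $P(E)=N|E|$. Assume that
\[
|g|\le\Lambda\le\frac1{50},\qquad|Dg|\le\frac n4,\qquad H\ge\frac{24}{25}\,n\qquad\text{on }\Sigma .
\]
Then $\A(E)\le10\,\Lambda$.
\end{prop}

\begin{proof}
We translate $E$ and $g$ so that $\av x=0$. Let $x^T$ be the tangential part of $x$, and set
\[
s=x\cdot\nu,\qquad f=s-1,\qquad w=x-\nu=x^T+f\nu,\qquad Y^2=n\av{|w|^2}.
\]
The functions $s$, $|x|^2$ and the components of $w$ belong to $\X$. The divergence theorem gives $\av\nu=0$ and $\av s=N|E|/P(E)=1$. Hence $\av w=0$ and $\av f=0$. Our aim is to bound $Y$.

\smallskip\noindent
$\bullet$ \emph{Step 1: a Poincar\'e inequality.} We have $|\II|^2\ge H^2/n$ and $(24/25)^2-1/4>2/3$. So (c) implies
\begin{equation}\label{poincare}
\av{|\nabla\phi|^2}\ge\frac{2n}3\av{(\phi-\av\phi)^2}\qquad\text{for every }\phi\in\X .
\end{equation}
Applied to the components of $w$, this gives
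\begin{equation}\label{XY}
\frac23\,Y^2\le\av{|\II-\mathrm{Id}|^2}.
\end{equation}
Next, $2f=|x|^2-1-|w|^2$ has zero average, so that
\[
f=\tfrac12\big(|x|^2-\av{|x|^2}\big)-\tfrac12\big(|w|^2-\av{|w|^2}\big).
\]
We apply \eqref{poincare} to $|x|^2/2$, whose gradient $x^T$ satisfies $|x^T|\le|w|$, and obtain
\begin{equation}\label{fL1}
n\av{|f|}\le\sqrt{\tfrac32}\;Y+Y^2 .
\end{equation}

\smallskip\noindent
$\bullet$ \emph{Step 2: a bound for the curvature.} From $\Delta x=-H\nu$ and $\Delta\nu=\nabla H-|\II|^2\nu$ we get
\[
\Delta\frac{|x|^2}2=n-Hs,\qquad\Delta s=J-|\II|^2s,\qquad\text{where }J=H+x^T\cdot\nabla H .
\]
Both right-hand sides are integrable, because $H$ and $\nabla H=-\nabla g$ are bounded. By \eqref{ibp},
\[
\av{Hs}=n,\qquad\av{|\II|^2s}=\av J,\qquad\av{|\nabla s|^2}=\av{|\II|^2s^2-Js}.
\]
Since $|\II-\mathrm{Id}|^2=|\II|^2-2H+n$, it follows that
\[
\av{|\nabla f|^2-|\II|^2f^2}=\av{(2-s)J-|\II|^2}=-\av{|\II-\mathrm{Id}|^2}+\av{(1-f)\,x^T\cdot\nabla H}.
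\]
We insert this in (c). By \eqref{ibp} we have $\av{x^T\cdot\nabla H}=\av{g\,(n-Hs)}$, while
\[
-f\,x^T\cdot\nabla H+(Dg\cdot\nu)f^2=f\,Dg\cdot w .
\]
Therefore
\begin{equation}\label{curv}
\av{|\II-\mathrm{Id}|^2}\le\av{g\,(n-Hs)}+\av{f\,Dg\cdot w}.
\end{equation}
Since $|f|\le|w|$, the last term is at most $Y^2/4$. For the other one, write $H=c-g$ with $c$ constant. The identity $\av{Hs}=n$ becomes $\av g=c-n-\av{gf}$, and thus
\[
\begin{split}
\av{g\,(n-Hs)}&=(n-c)\av g-c\av{gf}+\av{g^2(1+f)}\\
&=-(n-c)^2-n\av{gf}+\av{g^2(1+f)}\le\Lambda^2+\frac{51}{50}\,\Lambda\,n\av{|f|}.
\end{split}
\]
Combining this with \eqref{XY}, \eqref{fL1} and \eqref{curv}, we arrive at
\[
\frac23\,Y^2\le\Lambda^2+\frac{51}{50}\,\Lambda\Big(\sqrt{\tfrac32}\;Y+Y^2\Big)+\frac14\,Y^2 .
\]
Now $\frac{51}{50}\sqrt{3/2}<\frac54$ and $\frac23-\frac14-\frac{51}{2500}>\frac38$. Hence $3Y^2\le10\Lambda Y+8\Lambda^2$, that is,
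\begin{equation}\label{Y}
Y\le4\Lambda .
\end{equation}

\smallskip\noindent
$\bullet$ \emph{Step 3: the asymmetry.} We argue as for the weighted perimeters in \cite{BDR}. Let $|B_\rho|=|E|$ and $\alpha=|E\setminus B_\rho|/|E|$. The isoperimetric inequality and $P(E)=N|E|$ give $\rho\ge1$. By the divergence theorem,
\[
\av{|x|^2}\ge\av{|x|\,x\cdot\nu}=\frac{N+1}{N|E|}\int_E|x|\,dx .
\]
The last integral does not increase if we replace $E\cap B_\rho$ by a centered ball of the same measure, and $E\setminus B_\rho$ by an annulus of the same measure with inner radius $\rho$. Hence
\[
\av{|x|^2}\ge\rho\,\Big[(1-\alpha)^{1+\frac1N}+(1+\alpha)^{1+\frac1N}-1\Big]\ge1+\frac{N+1}{N^2}\,\alpha^2,
\]
where we used that the even coefficients of the binomial series of exponent $1+1/N$ are positive. Since $\av{|w|^2}=\av{|x|^2}-1$, we get $Y^2\ge(1-N^{-2})\,\alpha^2\ge\frac34\alpha^2$. By \eqref{Y},
\[
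\A(E)\le2\alpha\le\frac{16}{\sqrt3}\,\Lambda\le10\,\Lambda .\qedhere
\]
\end{proof}

\section{Third step: isoperimetric stability by selection}\label{sec:selection}

\subsection{Reduction to a stable set}
We prove the following form of Theorem \ref{thm:iso}. It implies that theorem, because $32\sqrt{N\delta}\ge2$ when $N\delta\ge1/256$.

\begin{theorem}\label{thm:small}
If $0<|E_0|<\infty$ and $N\delta(E_0)<1/256$, then $\A(E_0)\le21\sqrt{N\delta(E_0)}$.
\end{theorem}

The stable set to which we apply Proposition \ref{prop:stable} is provided by the next result.

\begin{prop}[Selection]\label{prop:sel}
Let $0<\Lambda\le1/64$, and let $E_0$ be a bounded set with $|E_0|=\omega_N$ and $N\delta(E_0)\le16\Lambda^2$. Then there are $g\in C^\infty(\R^N)$ and a $g$-stable set $E$, of measure $\omega_N\rho^N$, such that
\[
|g|\le\Lambda,\qquad|Dg|\le\frac n6,\qquad H+g=\frac n\rho\ \text{ on }\partial^*E,
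\]
and
\begin{equation}\label{sel}
N\rho^n\,\delta(E)+\Lambda\,\frac{|E\Delta E_0|}{\omega_N}\le32\,\Lambda^2 .
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:small}]
As $R\to\infty$ we have $P(E_0\cap B_R)\le P(E_0)$, $|E_0\cap B_R|\to|E_0|$ and $\A(E_0\cap B_R)\to\A(E_0)$. So we may assume that $E_0$ is bounded and, by scaling, that $|E_0|=\omega_N$. Take any $\Lambda$ with $\sqrt{N\delta(E_0)}/4<\Lambda\le1/64$, and let $g$ and $E$ be given by Proposition \ref{prop:sel}. By \eqref{sel},
\[
|\rho^N-1|\le\frac{|E\Delta E_0|}{\omega_N}\le32\Lambda\le\frac12,\qquad\delta(E)\le\frac{64\Lambda^2}{N}\le\frac1{128}.
\]
Set $r=N|E|/P(E)=\rho/(1+\delta(E))$. Then $r^2\le\rho^2\le3/2$, and in particular $r\le5/4$. The set $\widetilde E=E/r$ satisfies $P(\widetilde E)=N|\widetilde E|$ and is $\widetilde g$-stable for $\widetilde g(x)=r\,g(rx)$. Moreover
\[
|\widetilde g|\le\frac54\,\Lambda<\frac1{50},\qquad|D\widetilde g|\le\frac n4,\qquad
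\widetilde H=\frac n{1+\delta(E)}-\widetilde g\ge\frac{24}{25}\,n .
\]
Proposition \ref{prop:stable} gives $\A(E)\le\frac{25}2\Lambda$. We compare $E_0$ with the unit ball concentric with an optimal ball for $E$, and find
\[
\A(E_0)\le\frac{|E\Delta E_0|}{\omega_N}+\rho^N\A(E)+|\rho^N-1|\le\Big(32+\frac{75}4+32\Big)\Lambda\le84\,\Lambda .
\]
It remains to let $\Lambda$ decrease to $\sqrt{N\delta(E_0)}/4$.
\end{proof}

\subsection{Proof of the selection: a penalized problem}
Let $E_0$ and $\Lambda$ be as in Proposition \ref{prop:sel}. The potential $g$ will be a smooth version of $\Lambda(1-2\cdot1_{E_0})$. We regularize with a Gaussian kernel because the resulting estimates do not depend on the dimension, as in \cite{Le}.

\begin{lemma}\label{lm:g}
There is $g\in C^\infty(\R^N)$ with $|g|\le\Lambda$ and $|Dg|\le n/6$ such that, for every set $F$ of finite measure,
\[
\int_Fg\,dx-\int_{E_0}g\,dx\ge\Lambda\,|F\Delta E_0|-16\,\Lambda^2\omega_N .
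\]
\end{lemma}

\begin{proof}
Let $Z$ be a standard Gaussian vector in $\R^N$, and define
\[
\ell=\frac{12\,\Lambda}{\sqrt{2\pi}\,n},\qquad\chi(x)=\mathbb E\big[1_{E_0}(x+\ell Z)\big],\qquad g=\Lambda\,(1-2\chi).
\]
Clearly $g$ is smooth and $|g|\le\Lambda$. For every unit vector $z$,
\[
D\chi(x)\cdot z=\frac1\ell\,\mathbb E\big[1_{E_0}(x+\ell Z)\,Z\cdot z\big]\le\frac1\ell\,\mathbb E\,(Z\cdot z)_+=\frac1{\sqrt{2\pi}\,\ell},
\]
so that $|Dg|\le n/6$. Next we average the inequality $\|1_{E_0}(\cdot+y)-1_{E_0}\|_{L^1}\le\int_{\partial^*E_0}|y\cdot\nu|\,d\mathcal H^n$ over $y=\ell Z$, and get
\[
\|\chi-1_{E_0}\|_{L^1}\le\ell\,\sqrt{\frac2\pi}\;P(E_0)=\frac{12\,\Lambda}{\pi}\,\frac Nn\,\big(1+\delta(E_0)\big)\,\omega_N\le8\,\Lambda\,\omega_N .
\]
Here we used $N/n\le2$ and $\delta(E_0)\le1/512$. The function $g_0=\Lambda(1-2\cdot1_{E_0})$ satisfies $\int_Fg_0-\int_{E_0}g_0=\Lambda|F\Delta E_0|$. Since $\|g-g_0\|_{L^1}\le16\Lambda^2\omega_N$, the lemma follows.
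\end{proof}

With this $g$ we define
\[
\G(F)=P(F)-N\omega_N^{1/N}|F|^{n/N}+\int_Fg\,dx .
\]
Choose $R_0$ with $E_0\subset B_{R_0}$, and let $R=R_0+4N$. By compactness of sets of bounded perimeter and lower semicontinuity, $\G$ has a minimizer $E$ among the subsets of $B_R$. We impose no volume constraint.

\begin{lemma}\label{lm:min}
The minimizer $E$ satisfies \eqref{sel}, and $E\subset B_{R-N}$ up to a null set.
\end{lemma}

\begin{proof}
From $\G(E)\le\G(E_0)$ and Lemma \ref{lm:g} we get
\[
P(E)-N\omega_N^{1/N}|E|^{n/N}+\Lambda\,|E\Delta E_0|\le N\omega_N\,\delta(E_0)+16\,\Lambda^2\omega_N\le32\,\Lambda^2\omega_N .
\]
By the isoperimetric inequality, $|E\Delta E_0|\le\omega_N/2$. In particular $|E|>0$, and the previous display is \eqref{sel}.

Let $V(r)=|E\setminus B_r|$. For $r\ge R_0$ we have $V(r)\le\omega_N/2\le|E\cap B_r|$, and for a.e. $r$
\[
P(E)-P(E\cap B_r)=P(E\setminus B_r)+2V'(r)\ge N\omega_N^{1/N}V^{n/N}+2V'.
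\]
On the other hand, $\G(E)\le\G(E\cap B_r)$ and the concavity of $t\mapsto t^{n/N}$ give
\[
P(E)-P(E\cap B_r)\le n\,\omega_N^{1/N}\,|E\cap B_r|^{-1/N}\,V+\Lambda V\le(n+\Lambda)\,\omega_N^{1/N}V^{n/N}.
\]
Thus $-2V'\ge(1-\Lambda)\,\omega_N^{1/N}V^{n/N}$. As long as $V>0$, this implies $(V^{1/N})'\le-\omega_N^{1/N}/(3N)$. Hence $V(R_0+3N)=0$.
\end{proof}

The constraint $F\subset B_R$ is therefore inactive, and we can use the first and second variations of $\G$. The next lemma, proved in Appendix \ref{sec:app}, completes the proof of Proposition \ref{prop:sel}.

\begin{lemma}\label{lm:reg}
The minimizer $E$ is $g$-stable, and $H+g=n/\rho$ on $\partial^*E$, where $|E|=\omega_N\rho^N$.
\end{lemma}

\section{Final step: proof of the Main Theorem}\label{sec:final}

\subsection{The lower bound}
We may assume $|\Omega|=1$. Write $D=D(\Omega)=\tau\eta^2$ with $\eta\ge0$. We have to show that $\A(\Omega)^2\le20000\,\eta^2$. Since $\A(\Omega)<2$, we may assume $\eta^2\le1/5000$. Choose
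\[
\theta=\frac{N\tau}{6p}\le\frac16,\qquad\text{so that}\qquad\frac D\theta=\frac{6p}{N}\,\eta^2\le0.0012 .
\]
The level $t_1$ given by Lemma \ref{lm:level} satisfies
\[
N\delta(\Omega_{t_1})\le\frac Np\,\frac{D/\theta}{1-D/\theta}\le6.01\,\eta^2<\frac1{256}.
\]
By Theorem \ref{thm:small}, $a_1=\A(\Omega_{t_1})/2\le\frac{21}{2}\sqrt{6.01}\;\eta\le26\,\eta$.

We now divide the second inequality in \eqref{transfer} by $\tau$. Since $\tau\le\gamma$, we get
\[
\frac{25}{36}\,(\bar a-a_1)^2\le2\eta^2+\frac{\bar a^2}4,\qquad\text{hence}\qquad\frac56\,(\bar a-a_1)\le\sqrt2\,\eta+\frac{\bar a}2 .
\]
Therefore $\bar a\le\frac52a_1+3\sqrt2\,\eta\le69.3\,\eta$. Also $D/\gamma\le\eta^2\le\eta/70$. The first inequality in \eqref{transfer} now gives $\A(\Omega)\le140\,\eta$. Since $140^2<20000$, this proves \eqref{maineq}.\qed

\subsection{The upper bound}
We use two examples, according to the value of $\tau$.

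\smallskip\noindent
$\bullet$ \emph{The case $\tau=\gamma$.} Here $\gamma\le p/N\le1$. Let $\Omega$ be the union of two balls of measure $1/2$, so far apart that no ball of unit measure meets both. Then $\A(\Omega)=1$. Testing with functions supported in one of the two balls, we get $D(\Omega)\le2^\gamma-1\le\gamma$.

\smallskip\noindent
$\bullet$ \emph{The case $\tau=p/N$.} For small $\varepsilon>0$ let $L=\mathrm{diag}(e^{-\varepsilon},e^{\varepsilon/n},\dots,e^{\varepsilon/n})$, which has determinant $1$, and let $\Omega_\varepsilon=L(B_1)$. Let $U$ be a radial function achieving $\lambda_{p,q}(B_1)$. Testing with $U\circ L^{-1}$ gives
\[
1+D(\Omega_\varepsilon)\le\mathbb E\,|L^{-1}y|^p,
\]
where $y$ is uniformly distributed on the unit sphere. We have
\[
|L^{-1}y|^2=1+2\varepsilon\,W+2\varepsilon^2\,W'+O(\varepsilon^3),\qquad W=\frac{Ny_1^2-1}{n},\qquad W'=y_1^2+\frac{1-y_1^2}{n^2}.
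\]
From $\mathbb E\,y_1^2=1/N$ and $\mathbb E\,y_1^4=3/(N(N+2))$ we get $\mathbb E\,W=0$, $\mathbb E\,W^2=2/(n(N+2))$ and $\mathbb E\,W'=1/n$. Since $p\le N$ and $n(N+2)\ge N^2$,
\[
D(\Omega_\varepsilon)\le\frac{p\,(N+p)}{n\,(N+2)}\,\varepsilon^2+O(\varepsilon^3)\le\frac{2p}N\,\varepsilon^2+O(\varepsilon^3).
\]

To estimate the asymmetry, consider the slab $S=\{|x_1|<N^{-1/2}\}$. Among balls of radius $1$, the measure of the intersection with $S$ is largest for $B_1$. Hence every ball $B$ of radius $1$ satisfies
\[
|\Omega_\varepsilon\setminus B|\ge|\Omega_\varepsilon\cap S|-|B_1\cap S|=\frac{2\,\omega_{N-1}}{\sqrt N}\Big(1-\frac1N\Big)^{n/2}\varepsilon+O(\varepsilon^2).
\]
We have $(1-1/N)^n\ge1/e$, and $\omega_{N-1}/\omega_N\ge\sqrt{N/(2\pi)}$ by log-convexity of the Gamma function. Thus $\A(\Omega_\varepsilon)\ge4\varepsilon/\sqrt{2\pi e}+O(\varepsilon^2)$, and
\[
\limsup_{\varepsilon\to0}\frac{D(\Omega_\varepsilon)}{\A(\Omega_\varepsilon)^2}\le\frac{\pi e}4\,\frac pN<3\,\tau .
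\]
This completes the proof of the Main Theorem.\qed

\subsection{Proof of Corollary \ref{cor:free}}
For $p=q=2$ we have $\tau=2/N$. By the Main Theorem, the best constant in \eqref{bdv} lies between $10^{-4}\lambda_0/N$ and $6\lambda_0/N$, where $\lambda_0=|B|^{2/N}\lambda(B)$.

Let $u$ be the first eigenfunction of a ball of unit measure, with $\|u\|_{L^2}=1$. Jensen's inequality and the Euclidean logarithmic Sobolev inequality \cite{We} give
\[
0\le\int u^2\log u^2\,dx\le\frac N2\,\log\left(\frac2{\pi eN}\int|\nabla u|^2\,dx\right).
\]
Hence $\lambda_0\ge\pi eN/2>4N$, which proves the inequality.

Conversely, the test function $1-|x|^2$ gives $\lambda(B_1)\le N(N+4)/2$. Since $\omega_N^{2/N}\le2\pi e/N$, we get $\lambda_0\le3\pi eN$. The best constant is therefore at most $18\pi e<160$.\qed

\appendix
\section{Proof of Lemma \ref{lm:reg}}\label{sec:app}

None of the constants in this appendix enters the estimates above. Put $\Phi(t)=-N\omega_N^{1/N}t^{n/N}$. This function is smooth near $|E|>0$, and $\Phi'(|E|)=-n/\rho$.

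\smallskip\noindent
$\bullet$ \emph{Regularity.} Since $g$ is bounded and $E\subset B_{R-N}$, there are $K,r_0>0$ such that
\[
P(E)\le P(F)+K\,|E\Delta F|
\]
whenever $E\Delta F$ is compactly contained in a ball of radius less than $r_0$. Normalize $E$ so that $\partial E$ is the support of its perimeter measure. For sets with this minimality property the following facts hold \cite[Theorems 21.8, 21.11 and 28.1]{Ma}:
\begin{itemize}
\item[--] $\Sigma=\partial^*E$ is a $C^{1,\beta}$ hypersurface for every $\beta<1/2$, and it is relatively open in $\partial E$;
\item[--] $\mathcal H^n(\Sigma\cap B_r(x))\le Cr^n$ for all $x\in\partial E$ and small $r$, where $B_r(x)=x+B_r$;
\item[--] the singular set $\Sigma_0=\partial E\setminus\Sigma$ is empty if $N\le7$, and has Hausdorff dimension at most $N-8$ otherwise.
\end{itemize}
The first variation of $\G$ gives $H+g+\Phi'(|E|)=0$ on $\Sigma$ in the weak sense. As $g$ is smooth, $\Sigma$ is smooth by elliptic regularity, and $H+g=n/\rho$. This proves (b).

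\smallskip\noindent
$\bullet$ \emph{Cut-off functions.} We use the standard construction, as in \cite{SZ}. If $\Sigma_0$ is empty, take $\zeta_k=1$. Otherwise $\Sigma_0$ is compact and $\mathcal H^{n-2}(\Sigma_0)=0$. Cover it by finitely many balls $B_{r_i}(x_i)$ with $x_i\in\Sigma_0$, $r_i\le1/k$ and $\sum_ir_i^{n-2}\le1/k$. Let
\[
\zeta_k(x)=\min_i\,\min\left\{1,\Big(\frac{|x-x_i|}{r_i}-1\Big)_+\right\}.
\]
Then $\zeta_k$ has compact support in $\Sigma$ and tends to $1$ pointwise on $\Sigma$. For large $k$ we also have $\int_\Sigma|\nabla\zeta_k|^2\le C\sum_ir_i^{n-2}\le C/k$.

\smallskip\noindent
$\bullet$ \emph{Second variation.} For $f\in C_c^\infty(\Sigma)$ and small $t$, let $E_t$ be obtained from $E$ by moving each $x\in\Sigma$ to $x+tf(x)\nu(x)$. Then
\begin{align*}
P(E_t)&=P(E)+t\int_\Sigma Hf+\frac{t^2}2\int_\Sigma\Big(|\nabla f|^2+(H^2-|\II|^2)f^2\Big)+o(t^2),\\
\int_{E_t}h\,dx&=\int_Eh\,dx+t\int_\Sigma hf+\frac{t^2}2\int_\Sigma(Dh\cdot\nu+Hh)f^2+o(t^2),
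\end{align*}
for every smooth $h$. We use the second formula with $h=g$ and $h=1$. Since $H+g+\Phi'(|E|)=0$, the minimality of $E$ gives
\begin{equation}\label{second}
\int_\Sigma|\II|^2f^2\le\int_\Sigma\Big(|\nabla f|^2+(Dg\cdot\nu)f^2\Big)+\Phi''(|E|)\left(\int_\Sigma f\right)^2 .
\end{equation}
By density, \eqref{second} holds for compactly supported Lipschitz functions. Taking $f=\zeta_k$ and using Fatou's lemma, we get $\II\in L^2(\Sigma)$. This completes the proof of (a). Finally, if $f\in\X$ has zero average, we apply \eqref{second} to $\zeta_kf$ and let $k\to\infty$. This gives (c).\qed

\begin{thebibliography}{99}

\bibitem{AKN1} M. Allen, D. Kriventsov, R. Neumayer, Sharp quantitative Faber-Krahn inequalities and the Alt-Caffarelli-Friedman monotonicity formula, \emph{Ars Inven. Anal.} (2023), arXiv:2107.03505.

\bibitem{AKN2} M. Allen, D. Kriventsov, R. Neumayer, Quantitative resolvent and eigenfunction stability for the Faber-Krahn inequality, arXiv:2504.13053.

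\bibitem{ATW} F. Almgren, J. E. Taylor, L. Wang, Curvature-driven flows: a variational approach, \emph{SIAM J. Control Optim.} \textbf{31} (1993), 387--438.

\bibitem{BdC} J. L. Barbosa, M. do Carmo, Stability of hypersurfaces with constant mean curvature, \emph{Math. Z.} \textbf{185} (1984), 339--353.

\bibitem{BBJ} M. Barchiesi, A. Brancolini, V. Julin, Sharp dimension free quantitative estimates for the Gaussian isoperimetric inequality, \emph{Ann. Probab.} \textbf{45} (2017), 668--697.

\bibitem{BD} L. Brasco, G. De Philippis, Spectral inequalities in quantitative form, in \emph{Shape optimization and spectral theory}, De Gruyter Open, 2017, 201--281.

\bibitem{BDR} L. Brasco, G. De Philippis, B. Ruffini, Spectral optimization for the Stekloff-Laplacian: the stability issue, \emph{J. Funct. Anal.} \textbf{262} (2012), 4675--4710.

\bibitem{BDV} L. Brasco, G. De Philippis, B. Velichkov, Faber-Krahn inequalities in sharp quantitative form, \emph{Duke Math. J.} \textbf{164} (2015), 1777--1831.

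\bibitem{BZ} J. E. Brothers, W. P. Ziemer, Minimal rearrangements of Sobolev functions, \emph{J. Reine Angew. Math.} \textbf{384} (1988), 153--179.

\bibitem{CL} M. Cicalese, G. P. Leonardi, A selection principle for the sharp quantitative isoperimetric inequality, \emph{Arch. Ration. Mech. Anal.} \textbf{206} (2012), 617--643.

\bibitem{DEFFL} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank, M. Loss, Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence, \emph{Camb. J. Math.} \textbf{13} (2025), 359--430.

\bibitem{FiMP} A. Figalli, F. Maggi, A. Pratelli, A mass transportation approach to quantitative isoperimetric inequalities, \emph{Invent. Math.} \textbf{182} (2010), 167--211.

\bibitem{FJ} N. Fusco, V. Julin, A strong form of the quantitative isoperimetric inequality, \emph{Calc. Var. Partial Differential Equations} \textbf{50} (2014), 925--937.

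\bibitem{FMP1} N. Fusco, F. Maggi, A. Pratelli, The sharp quantitative isoperimetric inequality, \emph{Ann. of Math.} \textbf{168} (2008), 941--980.

\bibitem{FMP2} N. Fusco, F. Maggi, A. Pratelli, Stability estimates for certain Faber-Krahn, isocapacitary and Cheeger inequalities, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} \textbf{8} (2009), 51--71.

\bibitem{FZ} N. Fusco, Y. R.-Y. Zhang, A quantitative form of Faber-Krahn inequality, \emph{Calc. Var. Partial Differential Equations} \textbf{56} (2017), Paper No. 138.

\bibitem{GNR} M. Goldman, M. Novaga, B. Ruffini, The fractional Faber-Krahn inequality in sharp quantitative form, arXiv:2610.40232.

\bibitem{GMR} A. Guerra, J. M. Machado, J. P. G. Ramos, On the effective sharp stability of the Faber-Krahn inequality, arXiv:2609.07772.

\bibitem{HN} W. Hansen, N. Nadirashvili, Isoperimetric inequalities in potential theory, \emph{Potential Anal.} \textbf{3} (1994), 1--14.

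\bibitem{Le} M. Ledoux, Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space, \emph{Bull. Sci. Math.} \textbf{118} (1994), 485--510.

\bibitem{Ma} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{Me} A. Melas, The stability of some eigenvalue estimates, \emph{J. Differential Geom.} \textbf{36} (1992), 19--33.

\bibitem{SZ} P. Sternberg, K. Zumbrun, On the connectivity of boundaries of sets minimizing perimeter subject to a volume constraint, \emph{Comm. Anal. Geom.} \textbf{7} (1999), 199--220.

\bibitem{Ta} G. Talenti, Best constant in Sobolev inequality, \emph{Ann. Mat. Pura Appl.} \textbf{110} (1976), 353--372.

\bibitem{We} F. B. Weissler, Logarithmic Sobolev inequalities for the heat-diffusion semigroup, \emph{Trans. Amer. Math. Soc.} \textbf{237} (1978), 255--269.

\end{thebibliography}

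\end{document}
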